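\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
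\DeclareMathOperator{\dv}{div}

\title[QFCLT for Langevin dynamics]{Quenched functional central limit theorem for Langevin dynamics under first moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Brownian particle with inertia in a stationary ergodic potential $V$ rescales to a non-degenerate Brownian motion, for almost every potential and every initial state. This is the almost sure version of a 1985 theorem of Papanicolaou and Varadhan. The only quantitative assumption is that $\ee^{-V}$ and $\ee^{V}(1+|\nabla V|^2)$ have finite means. We also allow magnetic forces and obtain a local limit theorem in total variation. The main tool is a kinetic version of the maximal-function Sobolev inequality of Kolesnikov and Steenbeck.
\end{abstract}
\maketitle

\section{Quenched functional central limit theorem}

\subsection{The main results}

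Our model is the \emph{underdamped Langevin dynamics} in a random medium on $\R^d$, $d\ge1$. The position and velocity $Z_t=(X_t,v_t)$ of the particle solve
\begin{align}\label{eq:sde}
 \mathrm dX_t=v_t\dd t,\qquad
 \mathrm dv_t=\big[-\nabla V(X_t)+\Lambda(X_t)v_t-v_t\big]\dd t+\sqrt2\dd W_t .
\end{align}
Here $W$ is a standard Brownian motion, $V$ is a potential, and $\Lambda$ is a field of skew-symmetric matrices describing a magnetic force. The classical case is $\Lambda=0$. Units are chosen so that mass, friction and temperature equal one.

The environment $\omega=(V,\Lambda)$ lies in the space $\Omega$ of all such pairs of class $C^\infty$. Its law $\PP$ is a Borel probability measure which is invariant and ergodic under the shifts $\theta_x\omega=\omega(x+\cdot)$, $x\in\R^d$. The generator of \eqref{eq:sde} is
\begin{align}
 \cL=\cA+\cS,\qquad \cA=v\cdot\nabla_x+(\Lambda v-\nabla V)\cdot\nabla_v,\qquad \cS=\Delta_v-v\cdot\nabla_v .
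\end{align}
We write $P^\omega_z$ and $E^\omega_z$ for the \emph{quenched} law and expectation when $Z_0=z\in\R^{2d}$.

By a \emph{quenched functional central limit theorem (QFCLT)} we mean the following. There is a deterministic symmetric matrix $\Sigma\ge0$ such that, for $\PP$-a.a.\ $\omega$ and every $z$, the solution does not explode and $(\frac1nX_{n^2t})_{t\le T}$ converges in law under $P_z^\omega$ to $(\Sigma W_t)_{t\le T}$ in $C([0,T];\R^d)$, for all $T>0$.

The roles of conductance and resistance are played by
\begin{align}
 \mu(x)=\ee^{-V(x)},\qquad \nu(x)=\ee^{V(x)}\big(1+|\nabla V(x)|^2+|\Lambda(x)|^2\big),
\end{align}
where matrices carry the Hilbert--Schmidt norm.

\begin{theorem}[QFCLT]\label{thm:main}
Suppose that
\begin{align}\label{eq:moments}
 \E[\mu(0)]<\infty,\qquad \E[\nu(0)]<\infty .
\end{align}
Then the Langevin dynamics satisfies a QFCLT, and
\begin{align}\label{eq:Sigma}
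 \frac{2}{\E[\mu(0)]\,\E[\nu(0)]}\,I_d\le\Sigma^2\le 2I_d .
\end{align}
\end{theorem}

The second result gives the long-time profile of the Kramers equation, that is, of the forward equation of \eqref{eq:sde}. Let $g$ be the standard Gaussian density on $\R^d$, and let $\Gamma_t$ be the centered Gaussian density with covariance $t\Sigma^2$.

\begin{theorem}[Local limit theorem]\label{thm:local}
Assume \eqref{eq:moments}. For $\PP$-a.a.\ $\omega$ and every $z$, the Lebesgue density $p^\omega_t(z;\cdot)$ of $Z_t$ under $P^\omega_z$ satisfies
\begin{align}
 \int_{\R^{2d}}\Big|p^\omega_t(z;x,v)-\Gamma_t(x)\,\frac{\ee^{-V(x)}}{\E[\ee^{-V(0)}]}\,g(v)\Big|\dd x\dd v\xrightarrow[t\to\infty]{}0 .
\end{align}
\end{theorem}

\begin{remark}[The moment condition]\label{rem:sharp}
No mixing is assumed. For $\Lambda=0$, condition \eqref{eq:moments} covers all smooth ergodic Gaussian potentials and all Poisson potentials built from a smooth compactly supported bump. The exponent one on $\nu$ cannot be lowered. Section~\ref{sec:sharp} gives, in every dimension, a law with bounded $\mu$ and $\E[\nu(0)^p]<\infty$ for all $p<1$ which has no non-degenerate QFCLT. We do not claim that the gradient term in $\nu$ is optimal.
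\end{remark}

The earlier work closest to these theorems is the following.
\begin{enumerate}
\item Papanicolaou and Varadhan \cite{PV85} proved the diffusive limit of \eqref{eq:sde} for $\Lambda=0$, under boundedness assumptions on the potential; see also \cite[Chapter~13]{KLO12}. Benabou \cite{Ben06} allowed unbounded potentials. These results involve an average over the medium. To our knowledge, the almost sure statement for ergodic potentials has been open even when $V$ and all its derivatives are bounded. Theorem~\ref{thm:main} settles this question.

\item Periodic potentials were treated by Rodenhausen \cite{Rod89} and by Hairer and Pavliotis \cite{HP04,HP08}. In that case the process on the torus converges to equilibrium from every initial state, so the starting point causes no difficulty.

\item Much more is known without inertia. Quenched results go back to Osada \cite{Osa83}. Chiarini and Deuschel \cite{CD16} allowed degenerate coefficients with moments of orders $p$ and $-q$, where $1/p+1/q<2/d$. First moments were reached by Ba and Mathieu \cite{BM15} for periodic potentials, and by Kolesnikov and Steenbeck \cite{KS26} for ergodic conductances on $\mathbb Z^d$. For non-reversible walks see \cite{Tot18,Tot26}. In all these models the symmetric part of the generator moves the particle in space, whereas $\cS$ acts on the velocity alone.

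\item For kinetic equations without a potential, decay at the rate of the heat equation follows from hypocoercivity and Nash's inequality \cite{BDMMS20}. Space-time Poincar\'e inequalities for such equations are developed in \cite{AAMN24,CLW23}. We borrow their method on the unit scale.
\end{enumerate}

\subsection{Reduction and proof overview}

The guiding idea is due to Kolesnikov and Steenbeck \cite{KS26}, who build on \cite{BM15}. A Sobolev inequality survives under a first inverse moment if one discounts the places where the maximal function of the resistance is large. This inequality spreads out the law of the process. Equilibrium estimates can then be imported, one dyadic time scale after another. We adapt this scheme, but use no result of \cite{KS26} as an input.

From now on we assume \eqref{eq:moments} and add a constant to $V$ so that $\E[\mu(0)]=1$. We mostly drop $\omega$ from the notation. Put
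\[
 \pi(\mathrm dx\,\mathrm dv)=\mu(x)g(v)\dd x\dd v,\qquad P_\pi=\int P_z\,\pi(\mathrm dz),
\]
and let $\|\cdot\|_p$ be the norm of $L^p(\pi)$. A set $A\subset\R^d$ is identified with $A\times\R^d$. Open balls are denoted by $B_R(x)$, and $B_R=B_R(0)$. We fix smooth probability densities $\varphi$ and $\beta$, compactly supported in $B_1$ and $(0,1)$ respectively, and set $\varphi_r=r^{-d}\varphi(\cdot/r)$.

The spatial ergodic theorem says that, for $F\in L^1(\PP)$, the measures $F(\theta_{Ry}\omega)\dd y$ almost surely converge vaguely to $\E[F]\dd y$ as $R\to\infty$. In particular, almost surely,
\begin{align}\label{eq:vol}
 \pi(B_R)\le C^\omega R^d,\qquad R\ge1 .
\end{align}
The first two lemmas describe the equilibrium process. They need only $\E[\mu(0)]<\infty$ and are proved in Section~\ref{sec:confined}.

\begin{lemma}[Duality and dissipation]\label{lem:basic}
Let $\omega$ satisfy \eqref{eq:vol}.
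\begin{enumerate}
\item[(i)] The diffusions generated by $\cL$ and by $\cL^*=-\cA+\cS$ do not explode from any point. Their laws at positive times are equivalent to Lebesgue measure.
\item[(ii)] Their semigroups satisfy $\int f\,\sP_th\dd\pi=\int h\,\sP^*_tf\dd\pi$ for $f,h\ge0$. In particular, both preserve $\pi$.
\item[(iii)] For $f\in L^2(\pi)$, the function $f_s=\sP_s^*f$ solves $\partial_sf_s=\cL^*f_s$ in distributions, and
\begin{align}\label{eq:energy}
 \cE(f):=\int_0^1\|\nabla_vf_s\|_2^2\dd s\le\tfrac12\big(\|f\|_2^2-\|f_1\|_2^2\big).
\end{align}
\end{enumerate}
\end{lemma}

\begin{lemma}[Environment process]\label{lem:env}
The process $\eta_t=(\theta_{X_t}\omega,v_t)$ is stationary and ergodic when started from $\Q(\mathrm d\omega\,\mathrm dv)=\mu(0)g(v)\,\PP(\mathrm d\omega)\dd v$. Its time reversal is the corresponding process for $\cL^*$. If $F\in L^1(\Q)$, then for $\PP$-a.a.\ $\omega$ and Lebesgue-a.a.\ $z$,
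\[
 \frac1t\int_0^tF(\eta_s)\dd s\to\E_\Q[F]\qquad P_z^\omega\text{-a.s.}
\]
\end{lemma}

Next we correct the position so that it becomes a martingale.

\begin{proposition}[Corrector]\label{prop:corrector}
There is $\sigma\in L^2(\Q;\R^{d\times d})$ such that $\Sigma^2:=2\E_\Q[\sigma\sigma^{\mathsf T}]$ satisfies \eqref{eq:Sigma} and the following holds. For $\PP$-a.a.\ $\omega$ there is a smooth $\chi\colon\R^{2d}\to\R^d$ with $\cL(x+\chi)=0$, with $\nabla_v\chi(x,v)=\sigma(\theta_x\omega,v)$ almost everywhere, and with
\begin{align}\label{eq:sublinear}
 R^{-d}\,\pi\big(B_R\cap\{|\chi|>\eps R\}\big)\xrightarrow[R\to\infty]{}0\qquad\text{for all }\eps>0 .
\end{align}
\end{proposition}

By Lemma~\ref{lem:basic}(i), it will be enough to start the process from $q_0\pi$, where $q_0$ is a bounded probability density with respect to $\pi$. We write $P$ for this quenched law. The density of $Z_t$ is then $q_t=\sP_t^*q_0\le\|q_0\|_\infty$. Every statement about $P$ holds for $\PP$-a.a.\ $\omega$ and all such $q_0$. Constants $C$ without a subscript may depend on $d$, $\PP$, $\omega$ and $q_0$. Theorem~\ref{thm:main} reduces to the following proposition.

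\begin{proposition}[Tightness and subdiffusivity of the corrector]\label{prop:tight}
Under $P$, the processes $(\frac1nX_{n^2t})_{t\le T}$ are tight, and $\chi(Z_s)/\sqrt s\to0$ in probability as $s\to\infty$.
\end{proposition}

Combining tightness with sublinearity on average is a known strategy; see for instance \cite{BCKW21}. The difficulty is to show that the particle avoids the sparse set in \eqref{eq:sublinear}. Let $\cM h(x)=\sup_{R>0}\avg_{B_R(x)}h$ be the Hardy--Littlewood maximal function, and define
\begin{align}
 \kappa(x)=1+\mu(x)+\cM\nu(x)+\sup_{B_3(x)}\nu,\qquad G_k=\{x:\kappa(x)\le k\}.
\end{align}
The field $\kappa$ is stationary. It is almost surely locally bounded, because $\nu$ is continuous and its averages over $B_R$ converge. For $f\in L^2(\pi)$ we write $\av f=\int f\,g\dd v$ and introduce the coarse-grained function
\[
 f^{(r)}=\varphi_r*\int_0^1\beta(s)\av{f_s}\dd s,
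\]
which depends on $x$ only.

\begin{lemma}[Kinetic Sobolev inequality]\label{lem:sobolev}
Let $\omega$ satisfy \eqref{eq:vol}. For $f\in L^2(\pi)$, $k,r\ge1$ and $\lambda>0$,
\begin{align}
 \int_0^1\pi\big(G_k\cap\{|f_s-f^{(r)}|>\lambda\}\big)\dd s&\lesssim_d k^2r^2\lambda^{-2}\,\cE(f),\label{eq:poincare}\\
 \int_0^1\pi\big(G_k\cap\{|f_s|>\lambda\}\big)\dd s&\lesssim_{d,k}\lambda^{-2}\Big(1+\big(\|f\|_2/\lambda\big)^{4/d}\Big)\cE(f).\label{eq:sobolev}
\end{align}
\end{lemma}

From \eqref{eq:sobolev} we obtain a heat kernel bound of order $t^{-d/2}$, valid outside an event of small probability.

\begin{lemma}[Smoothing]\label{lem:smoothing}
There are a $P$-a.s.\ finite random time $t_*$ and events $D_{t,\ell}$, for integers $t\ge1$ and reals $\ell\ge1$, such that
\begin{align}
 P\big(\{t\ge t_*\}\setminus D_{t,\ell}\big)&\le C\ell^{-2/d},\label{eq:Dlikely}\\
 P\big(D_{t,\ell}\cap\{Z_{t+\cdot}\in A\}\big)&\le \ell\,t^{-d/2}\,P_\pi(Z\in A)\label{eq:dominate}
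\end{align}
for every measurable set $A$ of paths.
\end{lemma}

We combine this with two estimates on the path. Let $\tau_R=\inf\{t\ge0:|X_t|\ge R\}$ and $\osc_{h,T}(Y)=\sup\{|Y_s-Y_t|:s,t\in[0,T],\ |s-t|\le h\}$.

\begin{lemma}[Diffusive range]\label{lem:range}
For all $K>0$ we have $\limsup_{t\to\infty}P(\tau_{K\sqrt t}\le t)\le CK^{-2/d}$.
\end{lemma}

\begin{lemma}[Confined paths in equilibrium]\label{lem:confined}
For every $\omega\in\Omega$, all $R,r>0$ and $0<h\le T$,
\begin{align}
 P_\pi\big(X_0\in B_R,\ \osc_{h,T}(X_{\cdot\wedge\tau_R})\ge r\big)\lesssim_d\pi(B_R)\,\frac Th\,\ee^{-c_dr^2/h}.
\end{align}
The same holds for the diffusion generated by $\cL^*$.
\end{lemma}

We close the overview with the two points at which inertia changes the argument of \cite{KS26}.

\subsubsection{Spatial gradients from velocity gradients}

The Dirichlet form $\|\nabla_vf\|_2^2$ vanishes on all functions of $x$, so it satisfies no Sobolev inequality. For this reason $\cE$ measures the dissipation \emph{along the evolution}. Spatial gradients are recovered from the velocity moments
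\[
 \rho=\av f,\qquad j=\av{vf}=\av{\nabla_vf},\qquad \Theta=\av{(v\otimes v-I_d)f}=\av{v\otimes\nabla_vf}.
\]
The functions $1,v^1,\dots,v^d$ are orthonormal in $L^2(g)$, so Bessel's inequality gives
\begin{align}\label{eq:bessel}
 |j|^2+|\Theta|^2\le\av{|\nabla_vf|^2}.
\end{align}
In $L^2(g)$ the operator $\cS$ is symmetric and $\Lambda v\cdot\nabla_v$ is antisymmetric. Hence
\begin{align}\label{eq:identities}
\begin{aligned}
 \av{\cS f}&=0,&\qquad \av{\cA f}&=\dv j-j\cdot\nabla V,\\
 \av{v\,\cS f}&=-j,&\qquad \av{v\,\cA f}&=\nabla\rho+\dv\Theta-\Theta\nabla V-\Lambda j .
\end{aligned}
\end{align}
By a cutoff in $v$, these identities hold in distributions whenever $f,\nabla_vf\in L^2_{\rm loc}(\mathrm dx;L^2(g))$. For a solution, they express $\nabla\rho$ through $j$ and $\Theta$, which are controlled by \eqref{eq:bessel}. The coefficients that appear explain the definition of $\nu$.

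\subsubsection{Smoothing without a time change}

In \cite{KS26} the maximal-function weight is absorbed into the speed measure. Our form $\cE$ is not invariant under time changes, so we keep the original clock. A truncation in the style of Boccardo and Gallou\"et \cite{BG89} shows that the particle spends little time at points of $G_k$ where its density is high. By the ergodic theorem, it eventually spends half of its time in $G_k$. It must therefore often visit points of low density, and from such a visit on it is dominated by equilibrium. Finally, the Gaussian tail in Lemma~\ref{lem:confined} beats every volume factor. This gives the diffusive range without the entropy estimate used in \cite{KS26}.

\section{Proofs}

\subsection{The kinetic Sobolev inequality}

Let $\rho,j,\Theta$ be the moments of $f_s$, viewed as functions of $(s,x)\in(0,1)\times\R^d$. Lemma~\ref{lem:basic}(iii) and \eqref{eq:identities} give
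\begin{align}\label{eq:gradrho}
 \partial_s\rho=-\dv j+j\cdot\nabla V,\qquad
 \nabla\rho=-\partial_sj-\dv\Theta+\Theta\nabla V+\Lambda j-j .
\end{align}
Put $e(x)=\mu(x)\int_0^1\av{|\nabla_vf_s|^2}(x)\dd s$, so that $\int e\dd x=\cE(f)$. By \eqref{eq:bessel},
\begin{align}\label{eq:nue}
 \int_0^1\big(1+|\nabla V|^2+|\Lambda|^2\big)\big(|j|^2+|\Theta|^2\big)\dd s\le\nu e .
\end{align}
We treat the scales above and below one separately. The large scales follow the telescoping argument of \cite{KS26}.

\begin{lemma}[Pointwise control on large scales]\label{lem:large}
For $r\ge1$,
\begin{align}
 |f^{(1)}-f^{(r)}|\lesssim_d r\sqrt{\cM\nu\,\cM e},\qquad |f^{(r)}|\lesssim_d r^{-d/2}\sqrt{\cM\nu}\;\|f\|_2 .
\end{align}
\end{lemma}

\begin{proof}
Let $\bar\rho=\int\beta\rho\dd s$ and $\bar\Theta=\int\beta\Theta\dd s$. By \eqref{eq:gradrho},
\[
 \nabla\bar\rho=\bar F-\dv\bar\Theta,\qquad \bar F=\int_0^1\big[\beta'j+\beta(\Theta\nabla V+\Lambda j-j)\big]\dd s,
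\]
and \eqref{eq:nue} gives $|\bar F|+|\bar\Theta|\lesssim_d\sqrt{\nu e}$. We have $\partial_r\varphi_r=-\dv\psi_r$ with $\psi_r(y)=(y/r)\varphi_r(y)$. For $r\ge1$, both $\psi_r$ and $\nabla\psi_r$ are bounded by $C_dr^{-d}\one_{B_r}$. Moving the derivative from $\bar\Theta$ to $\psi_r$ and using Cauchy--Schwarz, we get
\[
 |\partial_rf^{(r)}(x)|=\Big|\sum_{i}(\psi_r^i*\partial_i\bar\rho)(x)\Big|\lesssim_d\avg_{B_r(x)}\sqrt{\nu e}\le\sqrt{\cM\nu(x)\,\cM e(x)} .
\]
Integration in $r$ proves the first bound. The second follows from
\[
 |f^{(r)}(x)|\lesssim_d\big(\avg_{B_r(x)}\mu^{-1}\big)^{1/2}\big(\avg_{B_r(x)}\mu\bar\rho^{\,2}\big)^{1/2},
\]
because $\mu^{-1}\le\nu$ and $\int\mu\bar\rho^{\,2}\dd x\le\sup_s\|f_s\|_2^2\le\|f\|_2^2$.
\end{proof}

On the unit scale we use Ne\v cas's inequality \cite[Chapter~I, Proposition~1.2]{Tem77}. It states that, for a bounded connected Lipschitz domain $O$ and $u\in L^2(O)$,
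\begin{align}\label{eq:necas}
 \|u-\avg_Ou\|_{L^2(O)}\le C_O\|\nabla u\|_{H^{-1}(O)} .
\end{align}

\begin{lemma}[The unit scale]\label{lem:unit}
For all $y\in\R^d$,
\begin{align}
 \int_0^1\int_{B_1(y)}\av{|f_s-f^{(1)}|^2}\dd x\dd s\lesssim_d\int_{B_2(y)}\nu e\dd x .
\end{align}
\end{lemma}

\begin{proof}
Let $O=(0,1)\times B_2(y)$ and $m=\avg_O\rho$. By \eqref{eq:gradrho} and \eqref{eq:nue}, the squared $H^{-1}(O)$-norm of $(\partial_s\rho,\nabla\rho)$ is at most $C_d\int_{B_2(y)}\nu e$. By \eqref{eq:necas}, so is $\|\rho-m\|^2_{L^2(O)}$, with a larger constant. On $B_1(y)$ we have $|f^{(1)}-m|\lesssim_d\|\rho-m\|_{L^2(O)}$. Finally, the Gaussian Poincar\'e inequality gives $\int_0^1\av{|f_s-\rho|^2}\dd s\le e/\mu\le\nu e$. The claim follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sobolev}]
Sum Lemma~\ref{lem:unit} over those $y\in d^{-1/2}\mathbb Z^d$ for which $B_1(y)$ meets $G_k$. These balls cover $G_k$, and $\nu\le k$ on each corresponding $B_2(y)$. Since $\mu\le k$ on $G_k$, Chebyshev's inequality yields
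\[
 \int_0^1\pi\big(G_k\cap\{|f_s-f^{(1)}|>\lambda/2\}\big)\dd s\lesssim_dk^2\lambda^{-2}\cE(f).
\]
Lemma~\ref{lem:large} and the weak-$(1,1)$ inequality for Lebesgue measure yield
\[
 \pi\big(G_k\cap\{|f^{(1)}-f^{(r)}|>\lambda/2\}\big)\le k\,\Big|\Big\{\cM e>\frac{c_d\lambda^2}{kr^2}\Big\}\Big|\lesssim_dk^2r^2\lambda^{-2}\cE(f).
\]
This proves \eqref{eq:poincare}. Now take $r=1\vee(C_d\sqrt k\,\|f\|_2/\lambda)^{2/d}$ with $C_d$ large. Then $|f^{(r)}|\le\lambda/2$ on $G_k$ by Lemma~\ref{lem:large}, and \eqref{eq:sobolev} follows from \eqref{eq:poincare} at level $\lambda/2$.
\end{proof}

\subsection{Smoothing}

Fix $\lambda>0$. For integers $n\ge0$ put
\[
 w_n=q_n\wedge\lambda,\qquad \Delta_n=\|w_n\|_2^2-\|\sP_1^*w_n\|_2^2 .
\]

\begin{lemma}[Total dissipation of the truncations]\label{lem:trunc}
We have $2\sum_n\cE(w_n)\le\sum_n\Delta_n\le2\lambda$.
\end{lemma}

\begin{proof}
The first inequality is \eqref{eq:energy}. For the second, let $\Psi(a)=2\int_0^a(u\wedge\lambda)\dd u$. For $a,b\ge0$,
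\[
 \Psi(a)-\Psi(b)-\Psi'(b)(a-b)=2\int_b^a(u\wedge\lambda-b\wedge\lambda)\dd u\ge(a\wedge\lambda-b\wedge\lambda)^2 .
\]
Take $a=q_n(z')$ and $b=q_{n+1}(z)=\sP_1^*q_n(z)$, and integrate against $\sP_1^*(z,\mathrm dz')$. The linear term vanishes. The right-hand side becomes at least the variance of $w_n$ under $\sP_1^*(z,\cdot)$. Integrating against the invariant measure $\pi(\mathrm dz)$ gives
\[
 \int\Psi(q_n)\dd\pi-\int\Psi(q_{n+1})\dd\pi\ge\Delta_n .
\]
Now sum over $n$ and use $0\le\Psi(a)\le2\lambda a$.
\end{proof}

\begin{lemma}[Time spent at high density]\label{lem:occupation}
For fixed $k\ge1$ there is $C<\infty$ such that, for all $\lambda>0$,
\begin{align}\label{eq:occupation}
 \sum_{n\ge0}\int_0^1P\big(q_n(Z_n)>\lambda,\ X_{n+s}\in G_k\big)\dd s\le C\lambda^{-2/d}.
\end{align}
\end{lemma}

\begin{proof}
For $s\le1$, duality gives
\[
 E_\pi\big[|w_n(Z_0)-\sP_s^*w_n(Z_s)|^2\big]=\|w_n\|_2^2-\|\sP_s^*w_n\|_2^2\le\Delta_n .
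\]
Hence, by the Markov property and Chebyshev's inequality,
\begin{align*}
 P\big(\lambda<q_n(Z_n)\le2\lambda,\ X_{n+s}\in G_k\big)&\le2\lambda\,P_\pi\big(w_n(Z_0)=\lambda,\ X_s\in G_k\big)\\
 &\le2\lambda\Big[4\lambda^{-2}\Delta_n+\pi\big(G_k\cap\{\sP_s^*w_n>\lambda/2\}\big)\Big].
\end{align*}
Integrate over $s$ and apply \eqref{eq:sobolev} to $w_n$, noting that $\|w_n\|_2^2\le\lambda$. After summing over $n$ with Lemma~\ref{lem:trunc}, we obtain
\[
 \sum_{n\ge0}\int_0^1P\big(\lambda<q_n(Z_n)\le2\lambda,\ X_{n+s}\in G_k\big)\dd s\lesssim_{d,k}1+\lambda^{-2/d}.
\]
The left-hand side vanishes for $\lambda\ge\|q_0\|_\infty$, so it is always at most $C\lambda^{-2/d}$. Summing this bound over the levels $2^i\lambda$, $i\ge0$, proves \eqref{eq:occupation}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing}]
Choose $k$ with $\Q(\kappa(0)\le k)>1/2$. By Lemma~\ref{lem:env} there is a $P$-a.s.\ finite $t_*$ such that $\int_0^t\one_{G_k}(X_s)\dd s\ge t/2$ for all $t\ge t_*$. Set $\lambda=\ell t^{-d/2}/4$ and
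\[
 D_{t,\ell}=\big\{q_n(Z_n)\le\lambda\text{ for at least }t/4\text{ of the integers }0\le n<t\big\}.
\]
On $\{t\ge t_*\}\setminus D_{t,\ell}$ we have
\[
 \sum_{n<t}\one_{\{q_n(Z_n)>\lambda\}}\int_0^1\one_{G_k}(X_{n+s})\dd s\ge\frac t4 .
\]
By Markov's inequality and \eqref{eq:occupation}, this has probability at most $Ct^{-1}\lambda^{-2/d}$, which gives \eqref{eq:Dlikely}. For \eqref{eq:dominate}, the Markov property and the invariance of $\pi$ give
\begin{align*}
 P\big(D_{t,\ell}\cap\{Z_{t+\cdot}\in A\}\big)&\le\frac4t\sum_{n<t}P\big(q_n(Z_n)\le\lambda,\ Z_{t+\cdot}\in A\big)\\
 &\le\frac{4\lambda}t\sum_{n<t}P_\pi(Z_{t-n+\cdot}\in A)=4\lambda\,P_\pi(Z\in A).\qedhere
\end{align*}
\end{proof}

\subsection{Reduction to diffusive range and confined paths}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
By \eqref{eq:Dlikely}, $\limsup_tP(D_{t,\ell}^c)\le C\ell^{-2/d}$. Fix $\eps>0$, $K,\ell\ge1$ and $\delta,h\in(0,T)$, and let $t=\lceil\delta n^2\rceil$. Suppose that $\tau_{\eps n}>t$ and $\osc_{hn^2,Tn^2}(X)\ge3\eps n$. Then an increment of size at least $\eps n$ and duration at most $hn^2$ occurs during $[t,Tn^2]$. So \eqref{eq:dominate}, Lemma~\ref{lem:confined} and \eqref{eq:vol} give
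\begin{align*}
 P\big(\osc_{hn^2,Tn^2}(X)\ge3\eps n\big)&\le P(\tau_{\eps n}\le t)+P(\tau_{Kn}\le Tn^2)+P(D_{t,\ell}^c)\\
 &\qquad+C\ell\,\delta^{-d/2}K^d\,\frac Th\,\ee^{-c_d\eps^2/h}.
\end{align*}
Let $n\to\infty$, then $h\to0$, and finally $K,\ell\to\infty$ and $\delta\to0$. By Lemma~\ref{lem:range} the right-hand side tends to zero. Since $X_0/n\to0$, this proves tightness.

For $s\ge1$ and $t=\lfloor s\rfloor$, the bound \eqref{eq:dominate} and the invariance of $\pi$ give
\[
 P\big(|\chi(Z_s)|>\eps\sqrt s\big)\le P(\tau_{K\sqrt s}\le s)+P(D_{t,\ell}^c)+\ell t^{-d/2}\pi\big(B_{K\sqrt s}\cap\{|\chi|>\eps\sqrt s\}\big).
\]
The last term vanishes as $s\to\infty$, by \eqref{eq:sublinear}. Now let $K,\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By It\^o's formula, $M_t=X_t+\chi(Z_t)-X_0-\chi(Z_0)$ is a continuous local martingale under $P$. The law of $Z_s$ is absolutely continuous, so the bracket of $M$ is $[M]_t=2\int_0^t\sigma\sigma^{\mathsf T}(\eta_s)\dd s$. By Lemma~\ref{lem:env}, $[M]_t/t\to\Sigma^2$ almost surely. For a continuous local martingale this implies that $\frac1nM_{n^2\cdot}$ converges in law to $\Sigma W$ \cite[Theorem~7.1.4]{EK86}. By Proposition~\ref{prop:tight}, the sequence $\frac1nX_{n^2\cdot}$ is tight and has the same finite-dimensional limits.

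Under $P_z^\omega$, the variable $Z_1$ has a density with respect to $\pi$, by Lemma~\ref{lem:basic}(i). This density is an $L^1(\pi)$-limit of bounded probability densities. The convergence therefore holds for $X_{1+\cdot}$ under $P^\omega_z$, and hence for $X$.
\end{proof}

\subsection{Diffusive range}

\begin{proof}[Proof of Lemma~\ref{lem:range}]
After changing $C$, it suffices to treat $K\ge1$ and $t=2^J$. For $0\le i\le J$ put
\[
 t_i=2^i,\qquad L_i=K2^{(J-i)/4},\qquad r_i=L_i\sqrt{t_i}.
\]
Then $r_J=K\sqrt t$ and $r_{i+1}=2^{1/4}r_i\ge\frac76r_i$. On the event
\[
 A_i=\{\tau_{r_i}>t_i,\ \tau_{r_{i+1}}\le t_{i+1}\},
\]
the path $X_{t_i+\cdot}$ starts in $B_{r_i}$ and leaves $B_{r_{i+1}}$ within time $t_i$. Apply Lemma~\ref{lem:smoothing} with $\ell=L_i$, and Lemma~\ref{lem:confined} with $R=r_{i+1}$, $r=r_i/6$ and $h=T=t_i$. Together with \eqref{eq:vol}, this gives
\[
 P(A_i\cap\{t_i\ge t_*\})\le CL_i^{-2/d}+CL_i^{d+1}\ee^{-c_dL_i^2/36}\le CL_i^{-2/d}.
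\]
Hence, for every fixed $m<J$,
\[
 P(\tau_{r_J}\le t_J)\le P(t_*>t_m)+P(\tau_{r_m}\le t_m)+C\sum_{i=m}^{J-1}L_i^{-2/d}.
\]
The sum is at most $CK^{-2/d}$. As $J\to\infty$ we have $r_m\to\infty$, so the middle term vanishes by non-explosion. Finally let $m\to\infty$.
\end{proof}

\subsection{Confined paths and the equilibrium process}\label{sec:confined}

This section does not depend on the previous ones. The first proof uses the forward--backward decomposition of Lyons and Zheng \cite{LZ88}, localized as by Takeda \cite{Tak89}.

\begin{proof}[Proof of Lemma~\ref{lem:confined}]
We modify the dynamics outside $O=B_R\times B_{R'}$. Choose a smooth $\widetilde V$ which equals $V$ on $B_R$, tends to $+\infty$ at infinity, and satisfies $\int\ee^{-\widetilde V}\dd x\le2\pi(B_R)$. Let $H=\widetilde V(x)+|v|^2/2$, take $\zeta\in C_c^\infty(\R)$ equal to one on $H(O)$, and set
\[
 \widetilde\cA=\zeta(H)\big[v\cdot\nabla_x+(\Lambda v-\nabla\widetilde V)\cdot\nabla_v\big],\qquad \widetilde\pi=\ee^{-\widetilde V}g\dd x\dd v .
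\]
The vector field in brackets is divergence-free and annihilates $H$. Thus $\widetilde\cA$ is a smooth, compactly supported vector field which is antisymmetric in $L^2(\widetilde\pi)$. On $O$ we have $\widetilde\cA=\cA$ and $\widetilde\pi=\pi$.

All derivatives of the coefficients of $\pm\widetilde\cA+\cS$ are bounded. Hence the two semigroups $\widetilde\sP_t$ and $\widetilde\sP_t^*$ preserve $C_b^\infty$, and integration by parts is justified. For $f,f'\in C_b^\infty$, the derivative in $s$ of $\int\widetilde\sP_s^*f\,\widetilde\sP_{t-s}f'\dd\widetilde\pi$ therefore vanishes, so the semigroups are adjoint. In the same way,
\begin{align}\label{eq:energytilde}
 \|\widetilde\sP_1^*f\|_{L^2(\widetilde\pi)}^2+2\int_0^1\|\nabla_v\widetilde\sP_s^*f\|_{L^2(\widetilde\pi)}^2\dd s=\|f\|_{L^2(\widetilde\pi)}^2 .
\end{align}

Start the diffusion with generator $\widetilde\cA+\cS$ from the normalization of $\widetilde\pi$. It is stationary, and its time reversal on $[0,T]$ has generator $-\widetilde\cA+\cS$. Let $b=\widetilde\cA v$. The velocity equations in the two time directions read
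\begin{align*}
 v_t-v_0&=\int_0^t\big(b(Z_s)-v_s\big)\dd s+\sqrt2\,W_t,\\
 v_0-v_t&=\int_0^t\big(-b(Z_s)-v_s\big)\dd s+\sqrt2\,(\widehat W_T-\widehat W_{T-t}),
\end{align*}
where each of $W$ and $\widehat W$ is a Brownian motion. Adding them removes the force:
\[
 \int_0^tv_s\dd s=\tfrac1{\sqrt2}\big(W_t+\widehat W_T-\widehat W_{T-t}\big).
\]
Cover $[0,T]$ by $\lceil T/h\rceil$ intervals of length $h$ and use the reflection principle. This shows that the left-hand side has $\osc_{h,T}\ge r$ with probability at most $C_d(T/h)\ee^{-c_dr^2/h}$.

Until it leaves $O$, the modified process coincides with the original one, and $X_t-X_0=\int_0^tv_s\dd s$. The total mass of $\widetilde\pi$ is at most $2\pi(B_R)$. So the asserted bound holds on the event that $|v|<R'$ up to time $T\wedge\tau_R$. The drift grows linearly in $v$ while $X\in B_R$, so $v$ cannot explode before $\tau_R$, and we may let $R'\to\infty$. For $\cL^*$ only the signs change.
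\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(i) Lemma~\ref{lem:confined} and \eqref{eq:vol} show that $P_\pi(X_0\in B_{R/2},\,\tau_R\le T)\to0$ as $R\to\infty$. Hence there is no explosion from almost every point. By Girsanov's theorem and localization, the law up to time $t$, restricted to survival, has a strictly positive density with respect to the law of the solution of $\mathrm dX=v\dd t$, $\mathrm dv=\sqrt2\dd W$. At times $t>0$ the latter process is a non-degenerate Gaussian vector. So, from any starting point, the law of $Z_t$ on survival is equivalent to Lebesgue measure. By the Markov property, explosion during $(t,\infty)$ has probability zero. Now let $t\downarrow0$. The argument for $\cL^*$ is the same.

(ii) Time reversal of the modified process gives duality for the processes killed on leaving $O$. Let $R=R'\to\infty$ and use monotone convergence. Taking $f=1$ or $h=1$ and using (i) gives invariance.

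(iii) Let $f\in C_c^\infty$. By (i), $\widetilde\sP_s^*f\to f_s$ pointwise and boundedly as $R=R'\to\infty$. On each bounded set, $\widetilde\cA=\cA$ and $\widetilde\pi=\pi$ eventually. So the equation passes to the limit, and \eqref{eq:energy} follows from \eqref{eq:energytilde} by weak lower semicontinuity. Both statements extend to $L^2(\pi)$ by linearity and density.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:env}]
Let $F\ge0$ be a functional of $(\eta_s)_{s\le t}$. Translation invariance gives
\[
 \E E_\pi\big[\varphi(X_0)\varphi(X_t+y)F\big]=\E E_\pi\big[\varphi(X_0-y)\varphi(X_t)F\big],\qquad y\in\R^d.
\]
Integration in $y$ yields $\E E_\pi[\varphi(X_0)F]=\E E_\pi[\varphi(X_t)F]$. The left-hand side is the mean of $F$ for the process started from $\Q$. By Lemma~\ref{lem:basic}(ii), the right-hand side is the mean of $F$ for the time reversal of the $\cL^*$-process started from $\Q$. This identifies the time reversal and shows that $\Q$ is invariant.

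Let $A$ be an invariant set of the Markov process $\eta$. By Lemma~\ref{lem:basic}(i), for $\Q$-a.a.\ $(\omega,v)$ we have $\one_A(\theta_x\omega,v')=\one_A(\omega,v)$ for almost all $(x,v')$. So $A$ agrees, up to a null set, with the shift-invariant event that $\one_A(\theta_x\omega,v')=1$ for almost all $(x,v')$. Hence $\Q(A)\in\{0,1\}$. The last assertion follows from Birkhoff's theorem, translation invariance and Fubini's theorem.
\end{proof}

\subsection{The corrector}

\begin{proof}[Proof of Proposition~\ref{prop:corrector}]
We identify stationary fields with their values at $x=0$. The vector fields $\partial_{v^i}$ and their commutators with the first-order part of $\cL$ span $\R^{2d}$. By H\"ormander's theorem \cite{Hor67}, a distribution $u$ is therefore smooth whenever $\delta u-\cL u$ is smooth for some $\delta\ge0$.

\emph{Step 1: the resolvent.} For a unit vector $\xi$ and $\delta\in(0,1]$, consider the stationary field
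\[
 u_\delta(z)=\int_0^\infty\ee^{-\delta t}E_z[\xi\cdot v_t]\dd t .
\]
By Lemma~\ref{lem:env}, the integral converges in $L^4(\Q)$, even with $|v_t|$ in place of $\xi\cdot v_t$. For $\psi\in C_c^\infty(\R^{2d})$, Dynkin's formula gives $\psi=\int_0^\infty\ee^{-\delta t}\sP_t^*(\delta-\cL^*)\psi\dd t$. By duality, almost surely,
\begin{align}\label{eq:resolvent}
 \delta u_\delta-\cL u_\delta=\xi\cdot v
\end{align}
in distributions. We take the smooth version of $u_\delta$, which is again stationary. Then
\[
 \tfrac12\cL(u_\delta^2)=|\nabla_vu_\delta|^2+\delta u_\delta^2-(\xi\cdot v)u_\delta .
\]
Integrate this against $\varphi(x)\zeta(v/N)\,\pi$, where $\zeta$ is a radially non-increasing smooth cutoff equal to one near the origin. For fixed $\omega$, the function $\cL^*[\varphi\,\zeta(\cdot/N)]$ is bounded by $C(1+|v|)\one_{B_1}(x)$ and tends to $-v\cdot\nabla\varphi$ as $N\to\infty$. Hence
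\[
 \int\varphi\,\big[|\nabla_vu_\delta|^2+\delta u_\delta^2-(\xi\cdot v)u_\delta\big]\dd\pi=-\frac12\int u_\delta^2\;v\cdot\nabla\varphi\dd\pi .
\]
The right-hand side has mean $-\frac12\E_\Q[u_\delta^2v]\cdot\int\nabla\varphi\dd x=0$. Thus $\nabla_vu_\delta\in L^2(\Q)$, and Gaussian integration by parts gives
\[
 \E_\Q\big[|\nabla_vu_\delta|^2+\delta u_\delta^2\big]=\E_\Q[\xi\cdot\nabla_vu_\delta]\le\|\nabla_vu_\delta\|_{L^2(\Q)} .
\]
We conclude that
\begin{align}\label{eq:apriori}
 \|\nabla_vu_\delta\|_{L^2(\Q)}\le1,\qquad \|\delta u_\delta\|_{L^2(\Q)}\le\sqrt\delta .
\end{align}

\emph{Step 2: spatial control.} Let $\rho_\delta,j_\delta,\Theta_\delta$ be the moments of $u_\delta$. From \eqref{eq:identities} and \eqref{eq:resolvent},
\begin{align}\label{eq:gradcorr}
 \nabla\rho_\delta=F_\delta+\delta j_\delta-\dv\Theta_\delta-\xi,\qquad F_\delta=j_\delta+\Lambda j_\delta+\Theta_\delta\nabla V .
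\end{align}
Put $e_\delta=\mu\av{|\nabla_vu_\delta|^2}$. Since $\Lambda j_\delta\perp j_\delta$, Cauchy--Schwarz and \eqref{eq:bessel} show that each of $|F_\delta|$, $|j_\delta|$ and $|\Theta_\delta|$ is at most $\sqrt{\nu e_\delta}$. The same computation applies to any element of $L^2(\Q;\R^d)$ in place of $\nabla_vu_\delta$. Therefore
\begin{align}\label{eq:linear}
 \text{the linear maps }\nabla_vu\mapsto F,\ j,\ \Theta\text{ from }L^2(\Q)\text{ to }L^1(\PP)\text{ have norm at most }\E[\nu(0)]^{1/2}.
\end{align}
In particular $\nabla(\varphi*\rho_\delta)$ is integrable. An integrable gradient of a smooth stationary field $U$ has mean zero: this is clear for the bounded fields $N\arctan(U/N)$, and follows for $U$ by dominated convergence. Convolving \eqref{eq:gradcorr} with $\varphi$ and taking means, we find
\begin{align}\label{eq:meanF}
 \E[F_\delta+\delta j_\delta]=\xi .
\end{align}

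Let $h_\delta=u_\delta-\varphi*\rho_\delta$. Repeat the proof of Lemma~\ref{lem:unit} with $O=B_2$ and with \eqref{eq:gradcorr} in place of \eqref{eq:gradrho}. This gives
\[
 \int_{B_1}\av{h_\delta^2}\dd x\lesssim_d1+\int_{B_2}\nu e_\delta\dd x .
\]
On $B_1$ we have $\kappa\ge1+\sup_{B_2}\nu$. Dividing by the latter quantity and taking means, we obtain from \eqref{eq:apriori} that
\begin{align}\label{eq:hbound}
 \E\big[\kappa(0)^{-1}\av{h_\delta^2}(0)\big]\lesssim_d1 .
\end{align}

\emph{Step 3: passage to the limit.} By \eqref{eq:apriori}, \eqref{eq:hbound} and Mazur's lemma, there are convex combinations $u_n$ of the fields $u_\delta$, $\delta\le1/n$, such that
\[
 \nabla_vu_n\to\sigma^\xi\ \text{ in }L^2(\Q),\qquad h_n\to h\ \text{ in }L^2\big(\kappa(0)^{-1}\PP\otimes g\dd v\big).
\]
We choose the same combinations for all basis vectors $\xi$. Then the limits are linear in $\xi$, and we write $\sigma^\xi=\sigma^{\mathsf T}\xi$. By \eqref{eq:linear}, $F_n$ and $\Theta_n$ converge in $L^1(\PP)$ to the fields $F$ and $\Theta$ associated with $\sigma^\xi$, and the terms $\delta j_\delta$ disappear. Hence $\E[F]=\xi$ by \eqref{eq:meanF}. Together with \eqref{eq:linear} and \eqref{eq:apriori}, this gives
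\[
 \E[\nu(0)]^{-1}\le\|\sigma^\xi\|_{L^2(\Q)}^2\le1,
\]
which is \eqref{eq:Sigma}.

By \eqref{eq:resolvent} and \eqref{eq:apriori}, we also have $\cL u_n\to-\xi\cdot v$ in $L^2(\Q)$. The weights $\mu$ and $\kappa^{-1}$ are locally bounded below. So, along a subsequence, all these stationary fields converge in $L^1_{\rm loc}$ for almost every $\omega$. By \eqref{eq:gradcorr}, the functions $\varphi*\rho_n-(\varphi*\rho_n)(0)$ then converge in $C^1_{\rm loc}$ to a function $\chi_0$ with
\[
 \nabla\chi_0=\varphi*F-\dv(\varphi*\Theta)-\xi .
\]
Thus $u_n-(\varphi*\rho_n)(0)$ converges in $L^1_{\rm loc}$ to
\[
 \xi\cdot\chi(x,v):=\chi_0(x)+h(\theta_x\omega,v).
\]
In distributions we have $\cL\chi=-v$ and $\nabla_v\chi=\sigma(\theta_x\omega,v)$. Hence $\chi$ has a smooth version, and $\cL(x+\chi)=0$.

\emph{Step 4: sublinearity.} The field $\nabla\chi_0$ is stationary, integrable and centered. By the spatial ergodic theorem, $(\nabla\chi_0)(R\,\cdot)$ is almost surely bounded in $L^1(B_1)$, and its integrals against functions in $C(\overline{B_1})$ tend to zero. The Poincar\'e inequality and Rellich's theorem give
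\[
 R^{-1}\big(\chi_0(R\,\cdot)-\avg_{B_R}\chi_0\big)\to0\qquad\text{in }L^1(B_1).
\]
Moreover, $\partial_R\avg_{B_R}\chi_0=\avg_{y\in B_1}y\cdot\nabla\chi_0(Ry)\to0$. So $R^{-1}\chi_0(R\,\cdot)\to0$ in $L^1(B_1)$. For every integer $N\le\eps R$,
\begin{align*}
 \pi\big(B_R\cap\{|\xi\cdot\chi|>2\eps R\}\big)&\le N\,\big|B_R\cap\{|\chi_0|>\eps R\}\big|\\
 &\qquad+\pi\big(B_R\cap\{\mu(x)+|h(\theta_x\omega,v)|>N\}\big).
\end{align*}
Divide by $|B_R|$ and let $R\to\infty$. The right-hand side tends to $\Q(\mu(0)+|h|>N)$. Letting $N\to\infty$ proves \eqref{eq:sublinear}.
\end{proof}

\subsection{The local limit theorem}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By \eqref{eq:vol} and the spatial ergodic theorem, the image of $\Gamma_T\pi$ under $(x,v)\mapsto x/\sqrt T$ converges weakly to $\Gamma_1\dd y$. For $0\le u\le T/2$ we have $|\Gamma_{T-u}-\Gamma_T|\le C(u/T)\Gamma_{2T}$, and so
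\begin{align}\label{eq:gammashift}
 \|\Gamma_{T-u}-\Gamma_T\|_1\le Cu/T,\qquad T\ge1 .
\end{align}
The operators $\sP_t^*$ are contractions of $L^1(\pi)$. Approximating the law of $Z_1$ as in the proof of Theorem~\ref{thm:main}, we see that it suffices to prove $\|q_T-\Gamma_T\|_1\to0$ for bounded $q_0$. For $\delta\in(0,1/2)$, contraction and \eqref{eq:gammashift} give
\begin{align}\label{eq:split}
 \|q_T-\Gamma_T\|_1\le\inf_{(1-\delta)T\le t\le T}\|q_t-\Gamma_t\|_1+C\delta+\sup_{u\le\delta T}\|\sP_u^*\Gamma_T-\Gamma_T\|_1 .
\end{align}

\emph{The last term.} By duality and invariance,
\[
 \|\sP_u^*\Gamma_T-\Gamma_T\|_1\le E_\pi\big|\Gamma_T(X_0)-\Gamma_T(X_u)\big|=2E_\pi\big(\Gamma_T(X_0)-\Gamma_T(X_u)\big)_+ .
\]
Let $K\ge1$. Distinguish whether $|X_0|<K\sqrt T$ and whether $|X_u-X_0|<\delta^{1/4}\sqrt T$. By Lemma~\ref{lem:confined} with $R=2K\sqrt T$, the last term of \eqref{eq:split} is at most
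\[
 2\int_{|x|\ge K\sqrt T}\Gamma_T\dd\pi+CK^d\big(\delta^{1/4}+\ee^{-c_d/\sqrt\delta}\big).
\]
This vanishes when we let $T\to\infty$, $\delta\to0$ and $K\to\infty$, in that order.

\emph{The infimum.} It remains to show that the infimum in \eqref{eq:split} tends to zero for fixed $\delta$. Let $\eps>0$. By \eqref{eq:dominate}, $\|(q_n-\ell n^{-d/2})_+\|_1\le P(D_{n,\ell}^c)$. Hence we can fix $\ell$ such that, with $\lambda=\ell T^{-d/2}$ and $T$ large,
\[
 \|q_n-q_n\wedge\lambda\|_1\le\eps\qquad\text{for all integers }n\in[T/2,T].
\]
Next fix $K$ with $\int_{|y|\ge K}\Gamma_1\dd y\le\eps$, and then an integer $k$ with $\ell\,|B_K|\,\Q(\kappa(0)>k)\le\eps$. Write $U=B_{K\sqrt T}$.

By Lemma~\ref{lem:trunc}, for large $T$ there is an integer $n\in[(1-\delta)T,T-1]$ such that $f=q_n\wedge\lambda$ satisfies $\cE(f)\le2\lambda/(\delta T)$. Let $r=\alpha\sqrt T$ for a small $\alpha>0$. Both $f_s$ and $f^{(r)}$ take values in $[0,\lambda]$. So \eqref{eq:poincare}, at level $\sqrt\alpha\,\lambda$, gives
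\[
 \int_0^1\int_U|f_s-f^{(r)}|\dd\pi\dd s\le\sqrt\alpha\,\lambda\,\pi(U)+\lambda\,\pi(U\setminus G_k)+C_dk^2\alpha/\delta\le3\eps
\]
if $\alpha$ is small and $T$ is large. Since $\|q_{n+s}-f_s\|_1\le\eps$, there is a time $t\in[n,n+1]$ with
\begin{align}\label{eq:closetoslow}
 \int_U|q_t-f^{(r)}|\dd\pi\le4\eps .
\end{align}

The functions $y\mapsto T^{d/2}f^{(r)}(\sqrt Ty)$ are bounded by $\ell$ and have Lipschitz constant at most $C_d\ell/\alpha$. Every sequence $T\to\infty$ therefore has a subsequence along which they converge uniformly on $B_K$ to some $\phi$, and along which $t/T\to a\in[1/2,1]$. Test \eqref{eq:closetoslow} with $\psi(x/\sqrt T)$, where $\psi\in C_c(B_K)$ and $|\psi|\le1$. Theorem~\ref{thm:main} and the spatial ergodic theorem give $|\int\psi\,(\Gamma_a-\phi)\dd y|\le4\eps$. Consequently
\[
 \lim\int_U|f^{(r)}-\Gamma_t|\dd\pi=\int_{B_K}|\phi-\Gamma_a|\dd y\le4\eps .
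\]
In the limit, each of $q_t\pi$ and $\Gamma_t\pi$ gives mass at most $\eps$ to the complement of $U$. So $\limsup\|q_t-\Gamma_t\|_1\le10\eps$ along the subsequence. Since $\eps$ and the original sequence were arbitrary, the infimum tends to zero.
\end{proof}

\subsection{Sharpness of the inverse moment}\label{sec:sharp}

We construct the example of Remark~\ref{rem:sharp}. The argument is the comparison with the overdamped diffusivity known from \cite{Ben06,HP08}. Let $\psi\colon\R\to[0,1]$ be smooth, supported in $(0,1)$ and equal to one on some interval. Take $\Lambda=0$ and
\[
 V(x)=c+\sum_{i\in\mathbb Z}Y_i\,\psi(x^1-i-U).
\]
Here the $Y_i$ are independent exponential variables of mean one, $U$ is independent and uniform on $[0,1]$, and $c$ is chosen so that $\E[\mu(0)]=1$. This law is stationary and ergodic, $\mu$ is bounded, and $\E[\nu(0)^p]<\infty$ for $p<1$. However, $\E[\mu(0)^{-1}]=\infty$.

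Let $a_\eps=c_\eps/(\mu+\eps)$, with $c_\eps$ chosen so that $\E[a_\eps(0)]=1$. Then $c_\eps\to0$ as $\eps\to0$. The field $a_\eps$ depends only on $x^1$, and $f=a_\eps v^1$ satisfies $\cS f=-f$. Start the environment process from $\Q$ and apply It\^o's formula to $f$ in both time directions, using Lemma~\ref{lem:env}. The terms containing $\cA f$ cancel, which leaves
\[
 2\int_0^{X_t^1}a_\eps(y)\dd y=2\int_0^tf(Z_s)\dd s=M+\widehat M .
\]
Each of the stochastic integrals $M$ and $\widehat M$ has second moment $2t\,\E[\mu a_\eps^2]\le2tc_\eps$. Hence $t^{-1/2}\int_0^{X^1_t}a_\eps$ has second moment at most $2c_\eps$.

Almost surely, $y^{-1}\int_0^ya_\eps\to1$ as $|y|\to\infty$. If a QFCLT holds, then $t^{-1/2}\int_0^{X^1_t}a_\eps$ converges in law to a centered Gaussian variable of variance $(\Sigma^2)_{11}$. Fatou's lemma gives $(\Sigma^2)_{11}\le2c_\eps$ for every $\eps>0$. So $\Sigma^2$ is degenerate. \qed

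\subsection*{Disclosure of AI use}
This note, including its proofs, was produced by an AI system.

\end{document}
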